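\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[hmargin=2.8cm,vmargin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Lz}{\Lambda_{\geq0}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\tb}{\textbf}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{im}
\renewcommand{\labelenumi}{(\roman{enumi})}
\title{Ideal-valued quasi-measures, spectral invariants,\\ and heavy sets}
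\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We express the quantum cohomology ideal-valued quasi-measure of Dickstein, Ganor, Polterovich and Zapolsky in terms of spectral invariants, on every closed symplectic manifold. As consequences, we prove their conjecture that a compact set is heavy if and only if it is SH-heavy, we show that a set is superheavy if and only if it is SH-full, and we extend quasi-multiplicativity to sets which commute only approximately. Finally, we show that the quasi-measure satisfies Poincar\'e duality on idempotents, but not in general: duality fails on an aspherical $10$-manifold.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Two ways to measure a set}

Floer theory measures a compact subset $K$ of a closed symplectic manifold $(M,\omega)$ in two ways. One uses spectral invariants, and leads to the heavy and superheavy sets of Entov and Polterovich \cite{EP09}. The other uses relative symplectic cohomology \cite{Var}, and assigns to $K$ an ideal in quantum cohomology \cite{DGPZ}. This paper answers the question:
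\begin{center}
\emph{How is this ideal determined by spectral invariants?}
\end{center}

Let $\Lambda$ be the Novikov field over a field $\F$ of characteristic zero, with variable $T$, valuation $\val$, and valuation ring $\Lz$. Put $A=QH^*(M)$, with coefficients in $\Lambda$. Each compact $L\subset M$ comes with a restriction map $\res_L\colon A=SH^*(M;\Lambda)\to SH^*(L;\Lambda)$. For compact $K$ and open $U$ put
$$\tau(K)=\bigcap_{L\text{ compact},\ L\cap K=\varnothing}\ker\res_L\,,\qquad \tau(U)=\bigcup_{K\text{ compact}\subset U}\tau(K)\,.$$
Two open sets \tb{commute} if they have the form $\{f>0\}$, $\{g>0\}$ for Poisson commuting smooth $f,g\geq0$. The following is the main theorem of \cite{DGPZ}.

\begin{thm}[Dickstein--Ganor--Polterovich--Zapolsky]\label{thm:DGPZ}
The function $\tau$ is an ideal-valued quasi-measure, invariant under symplectic isotopies. In particular, $\tau(U)*\tau(U')\subset\tau(U\cap U')$ if $U,U'$ commute, and $\tau(K)*\tau(K')=0$ for disjoint compact $K,K'$. If $K$ is displaceable, then $\tau(K)=0$ and $\tau(M\setminus K)=A$.
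\end{thm}

A compact set $K$ is \tb{SH-heavy} if $\tau(K)\neq0$, and \tb{SH-full} if $\tau(K)=A$.

Let $c(a;H)$ be the cohomological spectral invariant of a class $a\in A$ and a Hamiltonian $H$ (see Section \ref{s:prelim}). For a nonzero idempotent $e\in A$ and $H\in C^\infty(M)$ put $\mu_e(H)=\lim_{k\to\infty}c(e;kH)/k$. A nonempty compact set $K$ is \tb{$e$-heavy} if $\mu_e(H)\leq\max_KH$ for all $H$, and \tb{$e$-superheavy} if $\mu_e(H)\geq\min_KH$ for all $H$. We omit $e$ when $e=1$. The partial symplectic quasi-state of \cite{EP09} is $\zeta_e(H)=-\mu_e(-H)$. The strongest general comparison so far is the following.

\begin{thm}[{Mak--Sun--Varolg\"une\c s \cite[Theorem 1.7 and Remark 1.2]{MSV}}]\label{thm:MSV}
A compact set $K$ is $e$-heavy if and only if $\res_K(e)\neq0$. Moreover, SH-heavy sets are heavy, and superheavy sets are SH-full.
\end{thm}

The converses of the last two statements were left open. That heavy sets are SH-heavy is the remaining half of \cite[Conjecture 1.52]{DGPZ}. It is proved there for symplectically aspherical $M$ and sets approximated by contact-type regions with incompressible index-bounded boundary; see also \cite{Sun}. That SH-full sets are superheavy is proved in \cite[Theorem 1.13]{MSV} when $c_1|_{\pi_2(M)}=0$, under a finite boundary depth hypothesis. It is suggested there that SH-fullness may in general be the weaker condition.

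\subsection{The spectral formula}

\begin{defin}
For open $V\subset M$, the ideals of \tb{bounded} and of \tb{null} classes are
$$\cB(V)=\Big\{a\in A\ \Big|\inf_{H\in C_c^\infty(V)}c(a;H)>-\infty\Big\},\quad \cN(V)=\Big\{a\in A\ \Big|\sup_{H\in C_c^\infty(V)}c(a;H)=\infty\Big\}.$$
\end{defin}

We write $V\Subset U$ if $V$ is open and $\ol V\subset U$. The pairing $\langle a,b\rangle=\int_Ma*b$ on $A$ is nondegenerate. For a graded ideal $I$, the orthogonal complement $I^\perp$ is the annihilator of $I$.

Recall from \cite{BEP} that for compact sets $K,K',Z$, the invariant $pb_3(K,K',Z)$ is the infimum of the uniform norm $\|\{F,G\}\|$ over smooth $F,G$ with $F|_K\leq0$, $G|_{K'}\leq0$, and $(F+G)|_Z\geq1$.

\begin{defin}
Open sets $U,U'$ \tb{almost commute} if for all compact $K\subset U$ and $K'\subset U'$ there is $O\Subset U\cap U'$ with $pb_3(K,K',M\setminus O)=0$.
\end{defin}

\begin{exam}
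Let $f,g$ be uniform limits of smooth functions $f_i,g_i$ with $\|\{f_i,g_i\}\|\to0$. Then $\{f>0\}$ and $\{g>0\}$ almost commute. Indeed, choose $s>0$ with $f|_K,g|_{K'}\geq4s$, and put $O=\{f>s,\,g>s\}$. Then take $F=u\circ f_i$ and $G=u\circ g_i$, where $u\geq0$ equals $1$ on $(-\infty,2s]$ and $0$ on $[3s,\infty)$. In particular, commuting sets almost commute.
\end{exam}

\begin{thm}[\tb{Main theorem}]\label{thm:main}
Let $(M,\omega)$ be a closed symplectic manifold. Let $K\subset M$ be compact, let $U,U',V\subset M$ be open, and let $e\in A$ be a nonzero idempotent.
\begin{enumerate}
\item \tb{(spectral formula):}
$$\tau(K)=\bigcap_{V\Subset M\setminus K}\cB(V)\,,\qquad\tau(U)=\bigcup_{V\supset M\setminus U}\cB(V)\,.$$
\item \tb{(annihilator):} $\cB(V)=\cN(V)^\perp$, and $\tau(K)^\perp=\bigcup_{V\Subset M\setminus K}\cN(V)$.
\item \tb{(sharp vanishing):} $K$ is not $e$-heavy $\iff$ $e*\tau(K)=0$ $\iff$ $e\in\tau(M\setminus K)$.
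\item \tb{(fullness):} $K$ is $e$-superheavy $\iff$ $K$ meets every $e$-heavy set $\iff$ $e\in\tau(K)$.
\item \tb{(multiplicativity):} $\tau(U)*\tau(U')\subset\tau(U\cap U')$ whenever $U,U'$ almost commute.
\end{enumerate}
\end{thm}

Item (iii) replaces displaceability in Theorem \ref{thm:DGPZ} by a necessary and sufficient condition, and item (v) weakens the commutation hypothesis.

\subsection{Heavy and superheavy sets}

Taking $e=1$ in (iii) and (iv) settles both of the open converses.

\begin{coroll}\label{cor:conj}
A compact subset of a closed symplectic manifold is heavy if and only if it is SH-heavy. It is superheavy if and only if it is SH-full. \qed
\end{coroll}

By (i) and (iii), $K$ fails to be heavy exactly when $c(1;\cdot)$ is bounded below on the Hamiltonians supported in some neighborhood of $K$. It also follows that a partial quasi-state is determined by its heavy sets.

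\begin{coroll}\label{cor:simple}
For every nonzero idempotent $e$ and every $H\in C^\infty(M)$,
$$\zeta_e(H)=\max\big\{t\in\R\ \big|\ \{H\geq t\}\text{ is $e$-heavy}\big\}\,.$$
In particular $\zeta_e$ is simple in the sense of Kawasaki--Orita \cite{KO}: for every compact $K$, the number $\inf\{\zeta_e(f)\mid 0\leq f\leq1,\ f|_K=1\}$ is $0$ or $1$.
\end{coroll}

For the unit of a field factor of $A$ this follows from \cite{MSV}. Simplicity appears as a hypothesis in \cite{KO,D}; it implies that pseudoheavy sets are heavy \cite[Proposition 1.9]{KO}.

\subsection{Poincar\'e duality}

For the classical cohomology ideal-valued measure of a closed oriented manifold, the values on a compact set and on its complement are orthogonal complements of one another. The same statement for $\tau$ would be the natural strengthening of (iii). It turns out to be false.

\begin{thm}\label{thm:duality}
\begin{enumerate}
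\item For every compact $K$ we have $\tau(M\setminus K)\subset\tau(K)^\perp$, and these two ideals contain the same idempotents. In particular they coincide if $A$ is semisimple.
\item There are a closed aspherical symplectic $10$-manifold $M$ and a compact $K\subset M$ with $\tau(M\setminus K)\neq\tau(K)^\perp$.
\end{enumerate}
\end{thm}

In this example there are a compact set $W$ and a class $a\in\cN(M\setminus W)$ with $\res_W(a)\neq0$. Thus a quantum cohomology class can survive in $SH^*(W;\Lambda)$ while having representatives of arbitrarily high valuation. By Theorem \ref{thm:MSV} and Lemma \ref{lem:heavy} below, an idempotent cannot do so.

\subsection{Discussion}

The main step is a comparison of $\ker\res_L$ with $\cB(V)$, Proposition \ref{prop:compare}. One inclusion uses the fact that highly divisible classes die in the completion, which is also exploited in \cite{DGPZ,MSV}. The new point is that an arbitrary bounded class can be divided \emph{coherently}, with no index or boundary depth assumption. The other inclusion rests on the acyclic square of Floer complexes behind Varolg\"une\c s's Mayer--Vietoris theorem \cite{Var}. For Liouville domains, the link between vanishing of symplectic cohomology and boundedness of spectral invariants appears in \cite{BK,Mai}. The proof of (v) adapts the Poisson bracket estimates of \cite{EPZ,BEP}. The example uses Ostrover's displacement argument \cite{Ost} and a variant of Seyfaddini's spectral killers \cite{Sey}.

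We do not know whether duality can fail in dimension four, or on a simply connected manifold.

\medskip\noindent
\tb{Organization of the paper:} Section \ref{s:prelim} lists the facts from Floer theory that we use. Section \ref{s:main} contains the proofs of Theorem \ref{thm:main}, Corollary \ref{cor:simple}, and Theorem \ref{thm:duality}(i). The example is constructed in Section \ref{s:example}.

\section{Floer cohomology over the Novikov ring}\label{s:prelim}

We use the foundations of \cite{Var,DGPZ,MSV} and the sign conventions of \cite{DGPZ}. Thus $\iota_{X_H}\omega=-dH$, and the differential increases the action. Only contractible orbits are used.

\subsection{Floer complexes and restriction maps}

For a nondegenerate Hamiltonian $H$, let $CF(H)$ be the Floer complex over $\Lz$, in which each trajectory is weighted by $T$ raised to its topological energy. It is free of finite rank. By the Smith normal form, its cohomology $HF(H)$ is a finite direct sum of copies of $\Lz$ and of modules $\Lz/T^s\Lz$. The following facts are standard; see \cite{Var}, \cite[Sections 2 and 4]{DGPZ}, and \cite[Section 2]{MSV}.

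\begin{itemize}
\item[(F1)] For $H\leq H'$ there is a continuation map $\kappa\colon HF(H)\to HF(H')$. These maps are compatible with composition.
\item[(F2)] For a constant $s$ we have $CF(H+s)=CF(H)$, compatibly with continuation maps. Under this identification, for $s\geq0$ the map $\kappa\colon HF(H)\to HF(H+s)$ is multiplication by $T^s$.
\item[(F3)] The PSS isomorphism $HF(H)\otimes\Lambda\cong A$ gives maps $j_H\colon HF(H)\to A$ with $j_{H'}\kappa=j_H$. The kernel of $j_H$ is the torsion submodule, and
$$c(a;H)=\sup\{s\in\R\mid T^{-s}a\in\im j_H\}\,.$$
\item[(F4)] Let $L$ be compact, and let $H_1\leq H_2\leq\dots$ be nondegenerate and cofinal among Hamiltonians negative on $L$. Put $C=\varinjlim CF(H_i)$ and $\wh C=\varprojlim_rC/T^rC$, completed degreewise. Then $SH(L)=H(\wh C)$ and $SH(L;\Lambda)=SH(L)\otimes\Lambda$. Any nondegenerate $H$ which is negative on $L$ can serve as $H_1$. The resulting maps $\iota_H\colon HF(H)\to SH(L)$ are compatible with $\kappa$. If $H<0$ on all of $M$, then $\res_L(j_Hx)=\iota_H(x)\otimes1$.
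\end{itemize}

We also need the following special case of Varolg\"une\c s's acyclicity result \cite[Section 4]{Var}. We recall its proof.

\begin{lemma}\label{lem:square}
Let $U_\pm\subset M$ be open sets with disjoint closures. Let $G_-$ be negative on $U_-$ and zero elsewhere, and let $G_+$ be positive on $U_+$ and zero elsewhere. Assume that $E$, $E+G_-$, $E+G_+$, $E+G_-+G_+$ are nondegenerate, and that each of their $1$-periodic orbits lies in $U_-$ or in $U_+$. Then the sequence
$$HF(E+G_-)\xrightarrow{(\kappa,\kappa)}HF(E)\oplus HF(E+G_-+G_+)\xrightarrow{\kappa-\kappa}HF(E+G_+)$$
is exact.
\end{lemma}

\begin{proof}
Consider the total complex of the homotopy commutative square of continuation maps. Modulo the maximal ideal of $\Lz$, only solutions of zero topological energy contribute. These are the stationary cylinders over orbits along which two adjacent Hamiltonians of the square agree. They match the generators in pairs: an orbit in $U_-$ is unaffected by adding $G_+$, and an orbit in $U_+$ is unaffected by adding $G_-$. So the reduction is acyclic. The total complex is free of finite rank, so it is acyclic by Nakayama's lemma. The associated long exact sequence gives the claim.
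\end{proof}

\subsection{Spectral invariants}

Put $(H\#G)_t=H_t+G_t\circ(\phi_H^t)^{-1}$. Spectral invariants extend continuously to all Hamiltonians and have the following properties; see \cite{Oh,EP03,FOOO} and \cite[Section 2.1]{MSV}.

\begin{itemize}
\item[(S1)] $c(a;H)$ is finite for $a\neq0$, and $c(1;0)=0$. We have $c(xa;H)=\val x+c(a;H)$ for $x\in\Lambda$, and $c(a+b;H)\geq\min\{c(a;H),c(b;H)\}$, with equality if $a,b$ have no nonzero homogeneous components of the same degree.
\item[(S2)] $c(a;H)$ is nondecreasing in $H$, satisfies $c(a;H+s)=c(a;H)+s$, and is invariant under composing $H$ with a Hamiltonian diffeomorphism.
\item[(S3)] $c(a*b;H\#G)\geq c(a;H)+c(b;G)$.
\item[(S4)] For autonomous $H$ and $a\neq0$,
$$c(a;H)=\inf\big\{\val\langle a,b\rangle-c(b;-H)\ \big|\ \langle a,b\rangle\neq0\big\}\,.$$
\end{itemize}

Property (S4) is the duality formula \cite[Lemma 2.2]{EP03}. It is usually written as $c(a;H)=-\sup c(b;-H)$, taken over those $b$ for which $\langle a,b\rangle$ has nonzero constant term. The two forms are equivalent, by rescaling $b$ by powers of $T$.

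Any two functions in $C_c^\infty(V)$ have a common upper bound there. With (S1)--(S3), this shows that $\cB(V)$ and $\cN(V)$ are graded ideals. As $V$ grows, $\cB(V)$ decreases and $\cN(V)$ increases. By (S3) we also have $\mu_e(H)\geq c(e;H)$.

\section{Proof of Main Theorem \ref{thm:main}}\label{s:main}

\subsection{Kernels of restriction maps and bounded classes}

\begin{prop}\label{prop:compare}
Let $L\subset M$ be compact and let $V\subset M$ be open.
\begin{itemize}
\item[(a)] If $L\subset V$, then $\cB(V)\subset\ker\res_L$.
\item[(b)] If $V\Subset\Int L$, then $\ker\res_L\subset\cB(V)$.
\end{itemize}
\end{prop}

Item (i) of Theorem \ref{thm:main} follows at once. The formula for $\tau(K)$ holds because the compact sets $L\subset M\setminus K$ and the open sets $V\Subset M\setminus K$ interlace. For $\tau(U)$, let $K\subset U$ be compact, and choose $V$ with $M\setminus U\subset V\Subset M\setminus K$. Then $\tau(K)\subset\cB(V)$. Conversely, if $V\supset M\setminus U$, then $\cB(V)\subset\tau(M\setminus V)\subset\tau(U)$.

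For (a) we need an approximate Mittag-Leffler property.

\begin{lemma}\label{lem:ML}
Let $N$ be a finite direct sum of modules $\Lz/T^s\Lz$, and let $N_1\supset N_2\supset\dots$ be finitely generated submodules. Then $TN_j\subset N_m$ for all sufficiently large $j$ and all $m\geq j$.
\end{lemma}

\begin{proof}
Write $N=\Lz^r/R$ with $R$ free of rank $r$. The preimage $P_m\subset\Lz^r$ of $N_m$ is finitely generated and torsion-free over a valuation ring. Hence it is free, of rank $r$. Let $d_m$ be the valuation of the determinant of a basis of $P_m$. This sequence is nondecreasing, and it is bounded since $P_m\supset R$. So $d_m-d_j<1$ for large $j$ and all $m\geq j$. By Cramer's rule, $T^{d_m-d_j}P_j\subset P_m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}(a)]
Let $a\in\cB(V)$. We may assume that $a$ is homogeneous, and we work in its degree. Choose $\chi\in C_c^\infty(V)$ with $0\leq\chi\leq1$ and $\chi|_L=1$. For $k\geq0$ choose a nondegenerate $G_k$ within $2^{-k-3}$ of $-k\chi-2+2^{-k}$. Then
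$$0>G_0\geq G_1\geq\dots\,,\qquad G_k\geq-k\chi-2\,,\qquad G_k+k<0\ \text{ on }L\,.$$
The numbers $c(a;G_k)$ are bounded below. After multiplying $a$ by a power of $T$, we may therefore assume that $a\in\im j_{G_k}$ for all $k$.

\smallskip
\tb{Step 1: coherent lifts.} Let $N(k)\subset HF(G_k)$ be the torsion submodule. By Lemma \ref{lem:ML} we can choose $0=k_0<k_1<\dots$ with $k_{i+1}\geq k_i+2$ and
\begin{equation}\label{eq:ML}
T\,\kappa N(k_{i+1})\subset\kappa N(m)\quad\text{in }HF(G_{k_i})\,,\quad\text{for all }m\geq k_{i+1}\,.
\end{equation}
Write $P_i=HF(G_{k_i})$, and write $y|_i$ for the image in $P_i$ of $y\in P_m$, $m\geq i$. Choose $u_i\in P_i$ with $j(u_i)=a$. We construct $y_i\in P_{i+1}$ satisfying
$$j(y_i)=T^ia\,,\qquad y_{i+1}|_i=Ty_i|_i\,.$$
Put $y_0=u_1$. Given $y_i$, the element $y_i-T^iu_{i+2}|_{i+1}$ is torsion, by (F3). By \eqref{eq:ML} there is a torsion element $z\in P_{i+2}$ with $z|_i=T(y_i|_i-T^iu_{i+2}|_i)$. Then $y_{i+1}=T^{i+1}u_{i+2}+z$ has the required properties. The elements $x_i=y_i|_i\in P_i$ now satisfy
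$$j(x_0)=a\,,\qquad x_{i+1}|_i=Tx_i\,.$$

\smallskip
\tb{Step 2: divisibility.} Using (F2), regard $x_i$ as an element of $HF(G_{k_i}+k_i)$, and let $w_i\in SH(L)$ be its image under $\iota$. The Hamiltonian $G_{k_{i+1}}+k_i$ lies below both $G_{k_i}+k_i$ and $G_{k_{i+1}}+k_{i+1}$. The two continuation maps send $x_{i+1}\in HF(G_{k_{i+1}}+k_i)$ to $Tx_i$ and to $T^{k_{i+1}-k_i}x_{i+1}$, respectively. Hence
$$Tw_i=T^{s_i}\,(Tw_{i+1})\,,\qquad\text{where }s_i=k_{i+1}-k_i-1\geq1\,.$$
Represent $Tw_i$ by a cycle $z_i\in\wh C$, and write $z_i-T^{s_i}z_{i+1}=dv_i$. The series $v=\sum_{i\geq0}T^{s_0+\dots+s_{i-1}}v_i$ converges in $\wh C$, and $dv=z_0$. Thus $Tw_0=0$. By (F4), $\res_L(a)=w_0\otimes1=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}(b)]
We may assume that $V\neq\varnothing$ and $L\neq M$. Choose a Morse function $\rho$ with no critical values in $[-1,1]$, such that
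$$\ol V\subset U_-:=\{\rho<-1\}\,,\qquad\ol{M\setminus L}\subset U_+:=\{\rho>1\}\,.$$
Let $E=\eps\rho-\frac12$. Take $\eps>0$ so small that $-1<E<0$ and that the $1$-periodic orbits of $E$ are its critical points, all nondegenerate.

Let $a\in\ker\res_L$. After multiplying $a$ by a power of $T$, we have $a=j_E(x)$ and $\iota_E(x)=0$ in $SH(L)$, for some $x\in HF(E)$. We will show that $c(a;G)\geq-1$ for every $G\in C_c^\infty(V)$.

Fix such a $G$ and a number $D>\|G\|$. Use a cofinal sequence $(H_i)$ with $H_1=E$. A cycle representing $x$ is exact in $\wh C$, hence in $C/T^{D+1}C$. Therefore, for some $i$, it equals $dy+T^{D+1}z$ in $CF(H_i)$. Here $z$ is a cycle, since $CF(H_i)$ is free. So the image of $x$ in $HF(H_i)$ is divisible by $T^{D+1}$.

Choose $G_-$ negative on $U_-$ and zero elsewhere, with $-D<G_-<G$ on $U_-$. Choose $G_+$ positive on $U_+$ and zero elsewhere, with $E+G_++1>H_i$. This is possible because $H_i<0<E+1$ on $L$. In the region $\{|\rho|\leq1\}$ the four Hamiltonians of Lemma \ref{lem:square} have the same flow as $E$. This region is invariant and contains no $1$-periodic orbits. After small time-dependent perturbations of $G_\pm$, compactly supported in $U_\pm$, the hypotheses of the lemma hold.

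The image of $x$ in $HF(E+G_++1)$ is divisible by $T^{D+1}$. By (F2), this says that the image of $Tx$ in $HF(E+G_+)$ is divisible by $T^{D+1}$. By (F2) again, this image comes from $HF(E+G_+-D)$, and hence from $HF(E+G_++G_-)$. Lemma \ref{lem:square} now shows that $Tx$ comes from $HF(E+G_-)$. Consequently
$$c(a;G)\geq c(a;E+G_-)\geq-1\,.\qedhere$$
\end{proof}

\subsection{The annihilator}

We prove item (ii). Put $\ol c(b)=\sup_{H\in C_c^\infty(V)}c(b;H)$. By (S1) and (S2), $b\mapsto\exp(-\ol c(b))$ is a non-Archimedean seminorm on $A$, with kernel $\cN(V)$. For $a\neq0$, property (S4) gives
\begin{equation}\label{eq:dual}
\inf_{H\in C_c^\infty(V)}c(a;H)=\inf\big\{\val\langle a,b\rangle-\ol c(b)\ \big|\ \langle a,b\rangle\neq0\big\}\,.
\end{equation}
If $a\notin\cN(V)^\perp$, the right-hand side is $-\infty$. If $a\in\cN(V)^\perp$, then $\langle a,\cdot\rangle$ is a linear functional on the finite-dimensional normed space $A/\cN(V)$. The field $\Lambda$ is complete, so all norms on this space are equivalent and the functional is bounded. This means that the right-hand side of \eqref{eq:dual} is finite. Hence $\cB(V)=\cN(V)^\perp$.

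The ideals $\cN(V)$ with $V\Subset M\setminus K$ form a directed family, so their union is an ideal. By item (i), the orthogonal complement of this union is $\tau(K)$. This proves (ii). \qed

\subsection{Heaviness and superheaviness}

The following is a variant of an observation in \cite{MSV}.

\begin{lemma}\label{lem:heavy}
The following are equivalent: $K$ is not $e$-heavy; $e\in\cN(M\setminus K)$; $e\in\cN(V)$ for some $V\Subset M\setminus K$. In particular, a compact set which is not $e$-heavy has a compact neighborhood which is not $e$-heavy.
\end{lemma}

\begin{proof}
The case $K=\varnothing$ is trivial. If $K$ is not $e$-heavy, there is $H$ with $\max_KH<0<\mu_e(H)$. Choose $V\Subset M\setminus K$ and $H'\in C_c^\infty(V)$ with $H'\geq H$. Then $c(e;kH')\to\infty$, so $e\in\cN(V)\subset\cN(M\setminus K)$. Conversely, if $e\in\cN(M\setminus K)$, then $\mu_e(H)\geq c(e;H)>0$ for some $H$ vanishing on $K$. For the last assertion take the neighborhood $M\setminus V$.
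\end{proof}

\begin{proof}[Proof of item (iii) and of Theorem \ref{thm:duality}(i)]
By Lemma \ref{lem:heavy} and item (ii), $K$ is not $e$-heavy if and only if $e\in\tau(K)^\perp$, that is, $e*\tau(K)=0$. The inclusion $\tau(M\setminus K)\subset\tau(K)^\perp$ holds by Theorem \ref{thm:DGPZ}.

It remains to show that $e\in\tau(M\setminus K)$ when $K$ is not $e$-heavy. Let $L$ be a compact neighborhood of $K$ which is not $e$-heavy. By Theorem \ref{thm:MSV}, $\res_L(e)=0$. By Proposition \ref{prop:compare}(b), $e\in\cB(V)$ for any $V$ with $K\subset V\Subset\Int L$. So $e\in\tau(M\setminus K)$ by item (i).

Finally, in a semisimple algebra every ideal is generated by an idempotent.
\end{proof}

\begin{proof}[Proof of item (iv)]
An $e$-superheavy set meets every $e$-heavy set, directly from the definitions. If $K$ meets every $e$-heavy set, then $\res_L(e)=0$ for each compact $L$ disjoint from $K$, by Theorem \ref{thm:MSV}. So $e\in\tau(K)$.

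Now let $e\in\tau(K)$, let $H\in C^\infty(M)$, and let $t<\min_KH$. There are $V\Subset M\setminus K$ and $G\in C_c^\infty(V)$ with $H\geq t+G$. By item (i), the numbers $c(e;kG)$ are bounded below. Hence $\mu_e(H)\geq t+\mu_e(G)\geq t$, and $K$ is $e$-superheavy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
Let $t_0$ be the infimum of those $t$ for which $\{H\leq t\}$ is $e$-heavy. By the last assertion of Lemma \ref{lem:heavy}, the infimum is attained, so $\mu_e(H)\leq t_0$. For $t<t_0$, the set $\{H\geq t\}$ meets every $e$-heavy set. By (iv) it is $e$-superheavy, so $\mu_e(H)\geq t$. Thus $\mu_e(H)=t_0$. Replacing $H$ by $-H$ gives the formula.

If $K$ is $e$-heavy, then $\zeta_e(f)=1$ for every $f$ as in the statement. Otherwise we can choose $f$ supported in a compact set which is not $e$-heavy, and the formula gives $\zeta_e(f)=0$.
\end{proof}

\subsection{Multiplicativity}

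We prove item (v). Let $a\in\tau(U)$ and $b\in\tau(U')$. By (i) there are compact sets $K\subset U$ and $K'\subset U'$ with $a\in\cB(M\setminus K)$ and $b\in\cB(M\setminus K')$. By (S2) there is then a constant $C_0$ such that
$$c(a;H)\geq\min_KH-C_0\,,\qquad c(b;H)\geq\min_{K'}H-C_0\qquad\text{for all }H\in C^\infty(M)\,.$$
(If $K$ or $K'$ is empty, then $a$ or $b$ is zero and there is nothing to prove.) Choose $O\Subset U\cap U'$ with $pb_3(K,K',M\setminus O)=0$.

Given $\eta>0$, there are $F,G\geq0$ with $F|_K\leq\eta$, $G|_{K'}\leq\eta$, $F+G\geq1$ outside $O$, and $\|\{F,G\}\|\leq\eta$. To obtain them, compose the functions in the definition of $pb_3$ with $t\mapsto\frac12\big(t+\sqrt{t^2+4\eta^2}\big)$.

Let $H\in C_c^\infty(M\setminus\ol O)$ and $s=\|H\|$. Since $|G\circ\phi_F^t-G|\leq|t|\,\|\{F,G\}\|$, we have
$$H\geq-s(F+G)\geq(-sF)\#(-sG)-s^2\eta\,.$$
By (S3), $c(a*b;H)\geq-2C_0-2s\eta-s^2\eta$. Letting $\eta\to0$ gives $c(a*b;H)\geq-2C_0$. Thus $a*b\in\cB(M\setminus\ol O)$, and this ideal lies in $\tau(U\cap U')$ by (i). The proof of Theorem \ref{thm:main} is complete. \qed

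\section{Failure of Poincar\'e duality}\label{s:example}

Here we prove Theorem \ref{thm:duality}(ii). We construct compact sets $K\subset\Int W$ in an aspherical manifold $M$, and classes $a,b$ with $a*b\neq0$, for which the following two statements hold.

\begin{prop}\label{prop:a}
$a\in\cN(M\setminus W)$.
\end{prop}

\begin{prop}\label{prop:b}
$b\in\cN(V)$ for every open $V\supset K$.
\end{prop}

These imply the theorem. Since $M\setminus W\Subset M\setminus K$, Theorem \ref{thm:main}(ii) gives $a\in\tau(K)^\perp$. On the other hand, $a\notin\cN(V)^\perp=\cB(V)$ for every open $V\supset K$. So $a\notin\tau(M\setminus K)$ by Theorem \ref{thm:main}(i). Proposition \ref{prop:compare}(b) also shows that $\res_W(a)\neq0$, as stated in the introduction.

\subsection{Two estimates on aspherical manifolds}

On an aspherical manifold the quantum product is the cup product. Moreover, for nonzero $a\in H^*(M;\F)$, the number $c(a;H)$ lies in the action spectrum of $H$, which is nowhere dense \cite{Sch}. Call an autonomous Hamiltonian \tb{slow} if it has no nonconstant contractible closed orbits of period at most $1$. Both parts of the next lemma are well known \cite{Sch,Ost}.

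\begin{lemma}\label{lem:aspherical}
Let $M$ be aspherical and let $0\neq a\in H^*(M;\F)$.
\begin{itemize}
\item[(a)] If $H$ is slow and $a$ vanishes on $\{H<\max H\}$, then $c(a;H)=\max H$.
\item[(b)] If $F,J$ are autonomous and $\phi_J^1$ displaces $\supp F$, then $c(a;F\#J)=c(a;J)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $s\in(0,1]$, the number $c(a;sH)/s$ is a critical value of $H$ and depends continuously on $s$. So it is constant. For small $s$ it is the Morse-theoretic value $\sup\{t\mid a|_{\{H<t\}}=0\}$.

(b) The fixed points of $\phi_{sF}^1\phi_J^1$ are those of $\phi_J^1$. They lie outside $\supp F$, and their actions do not depend on $s$. So the continuous function $s\mapsto c(a;sF\#J)$ is constant.
\end{proof}

\subsection{The manifold and the set $W$}

Write $S^1=\R/\Z$. In this section $|\cdot|$ on $S^1$ denotes the distance to $0$. Let $\Phi\in SL(2,\Z)$ have eigenvalues $e^{\pm\gamma}$ with $\gamma>0$. Let
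$$P=(\R\times\T^2)/(x,z)\sim(x+1,\Phi z)$$
be its mapping torus, with the vector field $X=\partial_x$. Put
$$M=\Big((\R\times\T^2\times\T^2)/(x,z,\hat z)\sim(x+1,\Phi z,(\Phi^{-1})^{\mathsf T}\hat z)\Big)\times S^1_y\times\T^2_\theta\times\T^2_{\hat\theta}\,,$$
$$\omega=dx\wedge dy+dz\wedge d\hat z+d\theta\wedge d\hat\theta\,.$$
The universal cover of $M$ is $\R^{10}$, and $M$ is a $\T^4$-bundle over $Y=P\times S^1_y\times\T^2_\theta$. \emph{All sets and functions below are pulled back from $Y$}, and we use the same notation on $Y$ and on $M$.

The Hamiltonian flow of a function $H$ on $Y$ covers the flow of
$$\xi_H=(XH)\,\partial_y-(\partial_yH)\,X\,.$$
Over a zero of $\xi_H$ it acts by translations of the fiber, whose fundamental group injects into that of $M$. So $H$ is slow provided that $\xi_H$ has no nonconstant contractible closed orbits of period at most $1$.

Put $\alpha=[d\theta_1]$, $\beta=[d\theta_2-dy]$, and $a=\alpha\smile\beta$. Let $b$ be the pullback of the top class of $P\times S^1_y$. Then $a*b$ is the pullback of a top class of $Y$. It is nonzero, since the bundle $M\to Y$ has a section.

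Near the closed orbit $\{z=0\}$ of $X$ there are coordinates $(x,u,v)\in S^1\times\R^2$ on $P$ with $Xx=1$, $Xu=-\gamma u$, and $Xv=\gamma v$. They are obtained from the eigencoordinates of $\Phi$ by multiplying by $e^{\mp\gamma x}$. Rescale them so that the chart contains $\{|u|,|v|\leq e^{4\gamma}\}$. Put
$$\ell=-\gamma^{-1}\log|u|\,,\qquad r=-\gamma^{-1}\log|v|\,,\qquad\lambda=\ell+r\,,\qquad Q_s=\{\ell\geq-s,\ r\geq-s\}\,,$$
allowing the value $+\infty$. Where these functions are finite, $X\ell=1$, $Xr=-1$, and $X\lambda=0$. For an orbit of $X$ crossing the box $Q=Q_0$, the function $\ell$ is the time since entry, $r$ is the time until exit, and $\lambda$ is the length of the passage.

Fix $\delta=1/100$. Fix a smooth $g\colon\R^2\to[0,1]$ with maximum $1$, supported in $(\frac13,\frac23)\times(-\frac1{50},\frac1{50})$. Fix $c_0>0$ so small that $c_0g$ is slow on the plane. Finally, fix $0<\eps<\min\{c_0/6,10^{-3}\}$. Define two \tb{gates}
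$$E_0=Q\cap\{\ell\leq\delta,\ |x|\leq\delta\}\,,\qquad E_1=Q\cap\{r\leq\delta,\ |x|\leq\delta\}\,.$$
Let $W$ be the set of $(p,y,\theta)\in Y$ with $p\in Q$ and $|y|\leq\frac18$ for which at least one of the following holds:
\begin{equation}\label{eq:W}
|\theta_2-y|\geq\eps\,;\qquad p\in E_0\ \text{ and }\ |\theta_1|\geq\eps\,;\qquad p\in E_1\ \text{ and }\ |\theta_1-\tfrac12|\geq\eps\,.
\end{equation}
Define $K$ in the same way, with the following changes: $Q$ is replaced by $Q_{-\delta/10}$, the bound $\delta$ in the gates by $0.6\,\delta$, the bound $\frac18$ by $\frac1{10}$, and $\eps$ by $2\eps$. Then $K$ is compact and $K\subset\Int W$.

Over one passage and for fixed $\theta$, the set $W$ is a rectangle of length $\lambda$ with a thin slit along $y=\theta_2$. The gates may close the ends of this slit. A passage can meet both gates only if $\lambda$ is close to an integer. Passages with $\lambda$ close to a large integer will give Proposition \ref{prop:b}. The gaps between the integers will give Proposition \ref{prop:a}.

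\subsection{Proof of Proposition \ref{prop:a}}

Fix $D>0$. We will construct a time-dependent $G$ with $c(a;G)\geq0$ and $G\leq-D$ on $W$. This suffices: there is then $H\in C_c^\infty(M\setminus W)$ with $H\geq G+D-1$, and so $c(a;H)\geq D-1$.

Choose a smooth $k\colon S^1\to[0,1]$ with $k(0)=0$ and $k(t)=1$ for $|t|\geq\eps/2$. Choose an integer $n\geq10$ with $3D\|k'\|/n\leq\eps/2$.

\smallskip
\tb{Step 1: short passages.} Choose $J\geq0$ on $P$, supported in $Q_2\cap\{\lambda\leq n+0.5\}$ and equal to $(\ell+2)/2$ near $Q_1\cap\{\lambda\leq n+0.4\}$. Put $C_1=\max J$ and $C_2=C_1+D$. Using products of cutoff functions of $\ell$, $r$, $\lambda$, $y$, choose two more functions:
\begin{itemize}
\item $f\colon P\to[0,C_1]$, supported in $Q_3\cap\{\lambda\leq n+0.6\}$, equal to $C_1$ near $Q_2\cap\{\lambda\leq n+0.5\}$, and depending only on $\lambda$ near $Q$;
\item $F_-\leq0$, supported in $Q_1\cap\{\lambda\leq n+0.4\}\cap\{|y|\leq\frac15\}$, depending only on $\lambda$ near $W$, and equal to $-C_2$ on $W\cap\{\lambda\leq n+0.3\}$.
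\end{itemize}
Put $F=f+F_-$. Over the support of $F_-$, the map $\phi_J^1$ shifts $y$ by $\frac12$ and preserves $p$. So it displaces this support. Since $f$ commutes with both $J$ and $F_-$, we have $F=(F_-\#J)\#(f-J)$. By (S3) and Lemma \ref{lem:aspherical}(b),
$$c(1;F)\geq c(1;J)+c(1;f-J)\geq0\,,$$
because $J\geq0$ and $f-J\geq0$. On $W$ we have $\xi_F=0$, and
\begin{equation}\label{eq:F}
F\leq-D\ \text{ if }\lambda\leq n+0.3\,,\qquad F\leq C_1\ \text{ always}\,,\qquad F=0\ \text{ if }\lambda\geq n+0.6\,.
\end{equation}

\smallskip
\tb{Step 2: long passages.} Choose smooth functions $\psi,\eta,\chi$ with values in $[0,1]$ as follows:
\begin{itemize}
\item $\psi$ on $S^1$ equals $1$ for $|t|\leq2\delta$ and $0$ for $|t|\geq0.1$;
\item $\eta$ equals $0$ for $t\leq n+0.7$ and $1$ for $t\geq n+0.8$;
\item $\chi$ equals $1$ for $t\leq\frac14$ and $0$ for $t\geq\frac12$, and $\|\chi'\|\leq6$.
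\end{itemize}
Near $Q$ put
$$w=\tfrac12\big(1-\eta(\lambda)\big)\,\psi(x+r)+\tfrac12\,\eta(\lambda)\,\chi(r/n)\,.$$
This function is smooth, also where $uv=0$. Since $X(x+r)=0$, on $Q$ we have $|Xw|\leq3/n$, and $Xw=0$ where $\lambda\leq n+0.7$.

On $E_1$ we have $w=\frac12$. On $E_0\cap\{\lambda\geq n+0.3\}$ we have $w=0$. Indeed, there $\chi(r/n)=0$. If moreover $\lambda\leq n+0.8$, then $x+r=\lambda+(x-\ell)$ is at distance at least $0.2-2\delta$ from $\Z$, so $\psi(x+r)=0$.

Near $Q$, let $h$ be a nonincreasing function of $\lambda$, equal to $C_2$ for $\lambda\leq n+0.6$ and to $D$ for $\lambda\geq n+0.7$. Extend $w$ and $h$ smoothly to $P$, with $0\leq h\leq C_2$. Put
$$H_1=-h\,k(\theta_1-w)\,,\qquad H_2=-C_2\,k(\theta_2-y)\,.$$
The functions $-C_2k(\theta_1-w)$ and $H_2$ are slow, because the nonconstant orbits of their fields $\xi$ move at constant speed along $y$ and along $x$, respectively. The class $\alpha$ vanishes on $\{\theta_1\neq w\}$, and $\beta$ vanishes on $\{\theta_2\neq y\}$. By Lemma \ref{lem:aspherical}(a) and monotonicity, $c(\alpha;H_1)\geq0$ and $c(\beta;H_2)=0$. So $G_0=H_1\#H_2$ satisfies $c(a;G_0)\geq0$ and $G_0\leq0$.

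The flow of $\xi_{H_1}$ preserves $p$ and $\theta$, and moves $y$ at speed $XH_1$. On $Q$ we have $Xh=0$, and $Xw=0$ wherever $h\neq D$. Hence
$$|XH_1|\leq3D\|k'\|/n\leq\eps/2\quad\text{on }Q\,.$$
Consider a point of $W$ with $\lambda\geq n+0.3$. In the first case of \eqref{eq:W}, we have $H_2\circ(\phi_{H_1}^t)^{-1}=-C_2$ at this point for all $t\in[0,1]$. In the other two cases $H_1=-h$ there. Therefore
\begin{equation}\label{eq:G0}
G_0\leq-h\quad\text{on }W\cap\{\lambda\geq n+0.3\}\,.
\end{equation}

\smallskip
\tb{Step 3.} Put $G=F\#G_0$. Then $c(a;G)\geq c(1;F)+c(a;G_0)\geq0$. Since $\xi_F=0$ on $W$, we have $G=F+G_0$ there. We now apply \eqref{eq:F} and \eqref{eq:G0} on $W$:
\begin{itemize}
\item if $\lambda\leq n+0.3$, then $G\leq F\leq-D$;
\item if $n+0.3\leq\lambda\leq n+0.6$, then $G\leq C_1-C_2=-D$;
\item if $\lambda\geq n+0.6$, then $G\leq-h\leq-D$.
\end{itemize}
This proves the proposition. \qed

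\subsection{Proof of Proposition \ref{prop:b}}

For each integer $n\geq10$ we will construct a time-dependent $H$ with $H\leq0$ outside $K$ and $c(b;H)\geq(c_0-6\eps)n$. This suffices, since for any open $V\supset K$ such an $H$ is bounded above by a function in $C_c^\infty(V)$.

In the quadrant $u,v>0$ use the coordinates $\ell$ and $\sigma=(\lambda-n,\ x-\ell)$. In these coordinates $X=\partial_\ell$. Let $|\sigma|$ denote the maximum norm, and put
$$R=\big\{\delta/4\leq\ell\leq n-\delta/4\,,\ \ |\sigma|\leq\delta/10\,,\ \ |y|\leq\tfrac1{10}\big\}\subset Y\,.$$
The \tb{slit} $S\subset R$ consists of the points with $|\theta_2-y|\leq2\eps$ for which at least one of the following holds:
$$\tfrac\delta2\leq\ell\leq n-\tfrac\delta2\,;\qquad\ell\leq\tfrac\delta2\ \text{ and }\ |\theta_1|\leq2\eps\,;\qquad\ell\geq n-\tfrac\delta2\ \text{ and }\ |\theta_1-\tfrac12|\leq2\eps\,.$$
On $R$ we have $\ell,r\geq\delta/10$. If $\ell\leq\delta/2$, then $\ell,|x|\leq0.6\,\delta$. If $\ell\geq n-\delta/2$, then $r,|x|\leq0.6\,\delta$. Hence $R\setminus S\subset K$. All the fields $\xi$ used below preserve $\sigma$ and $\theta$.

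\smallskip
\tb{Step 1: a tall slow function.} Put
$$G=c_0n\,g(\ell/n,y)\,\chi_0(\sigma)\,,$$
where $\chi_0\geq0$ has maximum $1$ and is supported in $\{|\sigma|<\delta/20\}$. In the coordinates $(\ell/n,y)$, the field $\xi_G$ is the Hamiltonian field of $\chi_0(\sigma)c_0g$. So $G$ is slow. The set $\{G<\max G\}$ misses a fiber of $M\to P\times S^1_y$, so $b$ vanishes on it. By Lemma \ref{lem:aspherical}(a), $c(b;G)=c_0n$.

\smallskip
\tb{Step 2: moving $G$ off the slit when one end is open.} Choose a smooth function $m\colon S^1\to[\frac\delta2,n-\frac\delta2]$ of $\theta_1$, equal to $\frac\delta2$ for $|\theta_1|\leq4\eps$ and to $n-\frac\delta2$ for $|\theta_1-\frac12|\leq4\eps$. Choose a cutoff function $\chi_1$ supported in $\Int R\cap\{|y-\theta_2|<10\eps\}$ and equal to $1$ near
$$\big\{\tfrac\delta2\leq\ell\leq n-\tfrac\delta2\,,\ \ |y-\theta_2|\leq8\eps\,,\ \ |\sigma|\leq\delta/20\,,\ \ |\theta_2|\leq\tfrac1{30}\big\}\,.$$
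Let $\Psi$ be the time-one map of the Hamiltonian
$$(\log4)\,\big(\ell-m(\theta_1)\big)\,(y-\theta_2)\,\chi_1\,.$$
Put $G'=G\circ\Psi$. Then $c(b;G')=c_0n$, and $G'$ is supported in $\Int R\cap\{|\sigma|<\delta/20\}$. We claim that
\begin{equation}\label{eq:claim}
G'=0\ \text{ at each point of $S$ where }\ |\theta_2|\geq\tfrac1{30}\,,\ \text{ or }\ |\theta_1|\leq4\eps\,,\ \text{ or }\ |\theta_1-\tfrac12|\leq4\eps\,.
\end{equation}
If $|\theta_2|\geq\frac1{30}$, this holds because $\Psi$ preserves $\{|y-\theta_2|<10\eps\}$, and there $|y|>\frac1{50}$.

Now let $|\theta_2|\leq\frac1{30}$, $|\sigma|\leq\delta/20$, and $|\theta_1|\leq4\eps$, so that $m=\frac\delta2$. The hypersurface $\{\ell=m\}$ is invariant under the flow, so points with $\ell\leq m$ keep this property. The remaining points of $S$ have $m\leq\ell\leq n-\frac\delta2$. On them $\Psi$ acts by
$$(\ell-m,\ y-\theta_2)\mapsto\big(\tfrac14(\ell-m),\ 4(y-\theta_2)\big)\,.$$
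In both cases the image lies in $\{\ell<n/3\}$, where $G=0$. The case $|\theta_1-\frac12|\leq4\eps$ is symmetric, with image in $\{\ell>2n/3\}$. This proves \eqref{eq:claim}.

\smallskip
\tb{Step 3: cancelling $G'$ on the closed slit.} Put
$$F=-c_0n\,\chi_2(\theta,\sigma)\,\chi_3(\ell,y-\theta_2)\,,$$
where the cutoff functions take values in $[0,1]$ and are chosen as follows:
\begin{itemize}
\item $\chi_2=1$ where $|\theta_1|\geq4\eps$, $|\theta_1-\frac12|\geq4\eps$, $|\theta_2|\leq\frac1{30}$, and $|\sigma|\leq\delta/20$. It is supported where $|\theta_1|>2\eps$, $|\theta_1-\frac12|>2\eps$, $|\theta_2|<\frac1{20}$, and $|\sigma|<\delta/10$.
\item $\chi_3=1$ near $[\frac\delta2,n-\frac\delta2]\times[-2\eps,2\eps]$. It is supported in $(\frac\delta4,n-\frac\delta4)\times(-3\eps,3\eps)$.
\end{itemize}
Then $F\leq0$, $\supp F\subset\Int R$, and $\xi_F=0$ on $S$. By \eqref{eq:claim}, at each point of $S$ either $G'=0$ or $F=-c_0n$. So $H=F\#G'$ vanishes outside $R$, and on $S$ it equals $F+G'\leq0$. Therefore $H\leq0$ outside $K$.

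Finally, choose $J\colon P\to[0,6\eps n]$ equal to $6\eps\ell$ near the projection of $R$. Over $R$ its time-one map shifts $y$ by $6\eps$, so it displaces $\supp F$. We have $F=(F\#J)\#(-J)$. By (S3) and Lemma \ref{lem:aspherical}(b),
$$c(1;F)\geq c(1;J)+c(1;-J)\geq-6\eps n\,.$$
Hence $c(b;H)\geq c(1;F)+c(b;G')\geq(c_0-6\eps)n$. This proves Proposition \ref{prop:b}, and with it Theorem \ref{thm:duality}. \qed

\begin{thebibliography}{99}

\bibitem{BK} G.~Benedetti and J.~Kang. Relative Hofer--Zehnder capacity and positive symplectic homology. \emph{J. Fixed Point Theory Appl.} 24, 2022.

\bibitem{BEP} L.~Buhovsky, M.~Entov, and L.~Polterovich. Poisson brackets and symplectic invariants. \emph{Selecta Math.} 18, 2012.

\bibitem{D} A.~Dickstein. Quantitative thick-fiber property. arXiv:2611.31071.

\bibitem{DGPZ} A.~Dickstein, Y.~Ganor, L.~Polterovich, and F.~Zapolsky. Symplectic topology and ideal-valued measures. \emph{Selecta Math.} 30, 2024. arXiv:2107.10012.

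\bibitem{EP03} M.~Entov and L.~Polterovich. Calabi quasimorphism and quantum homology. \emph{Int. Math. Res. Not.}, 2003.

\bibitem{EP09} M.~Entov and L.~Polterovich. Rigid subsets of symplectic manifolds. \emph{Compos. Math.} 145, 2009.

\bibitem{EPZ} M.~Entov, L.~Polterovich, and F.~Zapolsky. Quasi-morphisms and the Poisson bracket. \emph{Pure Appl. Math. Q.} 3, 2007.

\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono. Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory. \emph{Mem. Amer. Math. Soc.} 260, 2019.

\bibitem{KO} M.~Kawasaki and R.~Orita. Existence of pseudoheavy fibers of moment maps. \emph{Commun. Contemp. Math.} 23, 2021.

\bibitem{Mai} P.-A.~Mailhot. The spectral diameter of a Liouville domain and its applications. Preprint, 2022.

\bibitem{MSV} C.~Y.~Mak, Y.~Sun, and U.~Varolg\"une\c s. A characterization of heaviness in terms of relative symplectic cohomology. \emph{J. Topol.} 17, 2024. arXiv:2301.12625.

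\bibitem{Oh} Y.-G.~Oh. Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds. In \emph{The breadth of symplectic and Poisson geometry}, Birkh\"auser, 2005.

\bibitem{Ost} Y.~Ostrover. A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds. \emph{Commun. Contemp. Math.} 5, 2003.

\bibitem{Sch} M.~Schwarz. On the action spectrum for closed symplectically aspherical manifolds. \emph{Pacific J. Math.} 193, 2000.

\bibitem{Sey} S.~Seyfaddini. Spectral killers and Poisson bracket invariants. \emph{J. Mod. Dyn.} 9, 2015.

\bibitem{Sun} Y.~Sun. Heavy sets and index bounded relative symplectic cohomology. arXiv:2206.00066.

\bibitem{Var} U.~Varolg\"une\c s. Mayer--Vietoris property for relative symplectic cohomology. \emph{Geom. Topol.} 25, 2021. arXiv:1806.00684.

\end{thebibliography}

\end{document}
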